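\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\op}{\operatorname}
\newcommand{\Bun}{\op{Bun}_G}
\newcommand{\End}{\op{End}}
\newcommand{\Spec}{\op{Spec}}
\newcommand{\tr}{\op{tr}}
\newcommand{\ord}{\op{ord}}
\newcommand{\ad}{\op{ad}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
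\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title{Schwartz densities on the stack of $G$-bundles in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus at least two over a local field of characteristic $p>0$, and let $G$ be a split semisimple group for which $p$ is very good. We show that a Schwartz $\kappa$-density on the stack of $G$-bundles on $C$, with $\op{Re}\kappa\geq 1/2$, has absolutely convergent and locally constant orbital integrals on the very stable locus. For $\kappa=1/2$ the orbital integral is square integrable. Both statements were conjectured by Braverman and Kazhdan.

The proof does not use resolution of singularities. It rests on an inequality for two degenerations of the same $G$-bundle, and on the local triviality of a compactified diagonal of the stack.
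\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We compare two spaces of automorphic functions attached to a smooth projective curve, $C$, over a local field, $F$, and a split semisimple group, $G$. The first is the Schwartz space of half-densities on the stack $\Bun$, where Hecke operators are defined by convergent integrals. The second is the Hilbert space of square integrable half-densities, which is the setting of the analytic Langlands correspondence \cite{EFK23}. A map from the first to the second should be given by integration along orbits, and this raises three questions:
\begin{itemize}
\item whether the integrals converge at very stable bundles,
\item whether they are locally constant there, and
\item whether the resulting half-density is square integrable.
\end{itemize}
Braverman and Kazhdan conjectured that all three have a positive answer when $C$ has genus $g\geq 2$ \cite[Conjecture 3.5, (1) and (3)]{BK22}. This paper treats fields $F$ of positive characteristic.

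We first recall the definitions. An open substack of $\Bun$ of finite type can be presented as $Z/H$, with $Z$ a smooth variety and $H=GL_N$. A Schwartz $\kappa$-density on $\Bun$ is represented, for some such presentation, by a locally constant, compactly supported section $\varphi$ of $|\omega_Z|^\kappa$ on $Z(F)$. Its \emph{orbital integral} is
\[
I(\varphi):=\int_{H(F)} h^\ast\varphi\;|dh|.
\]
Because $\Bun$ is not separated, an orbit usually meets the support of $\varphi$ in a noncompact set, even if it is the orbit of a stable bundle. A bundle is \emph{very stable} if it carries no nonzero nilpotent Higgs field.

\begin{thm}[preliminary statement]\label{thm_prelim}
Let $F$ be a local field whose characteristic is positive and very good for $G$, and let $g\geq 2$. If $\varphi$ is a Schwartz $\kappa$-density on $\Bun$ and $\op{Re}\kappa\geq 1/2$, then $I(\varphi)$ converges absolutely at every very stable bundle and is locally constant on the very stable locus. If $\kappa=1/2$, then $I(\varphi)$ is square integrable.
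\end{thm}

\begin{rem}
The precise version is Theorem \ref{thm_main}. There is no hypothesis on the reduction of $C$, and for $G=SL_n$ there is none on the characteristic (Remark \ref{rem_SL}). For other groups we leave open the finitely many primes which are not very good. We do not discuss part (2) of the conjecture, which concerns continuity at stable bundles. Nor do we discuss the assertion, stated in \cite{BK22} as a separate claim, that the whole Schwartz space comes from one substack of finite type.
\end{rem}

A linear example shows what governs convergence. Let $\Gm$ act on $\bA^m\times\bA^n$ with weights $1$ and $-1$, and let $\varphi$ be the half-density given by the characteristic function of the unit ball. Then $\int \varphi\cdot t^\ast\varphi=\max(|t|,|t|^{-1})^{-(m+n)/2}$, so the rate of decay is half the sum of the absolute values of the weights. Now let $\Gm$ act on a $G$-bundle through a dominant cocharacter $\mu$. By Riemann--Roch, the corresponding sum for the tangent complex of $\Bun$ is
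\begin{equation}\label{eqn_width}
(2g-2)\sum_{\alpha>0}\langle\alpha,\mu\rangle,
\end{equation}
which is positive and does not depend on the degrees of the root bundles. The stack $\Bun$ is not covered by linear examples, but we will show that \eqref{eqn_width} remains a lower bound for the relevant order of vanishing along any pair of degenerations of a bundle.

The closest earlier results concern groups of rank one. Braverman, Kazhdan, and Polishchuk proved part (1) of the conjecture for $SL_2$, using an explicit description of the specializations of a very stable bundle of rank two \cite{BKP24}. Kazhdan and Polishchuk introduced the $L^2$-norm on the Schwartz space of a general stack, and proved that it is finite for parabolic $PGL_2$-bundles on $\bP^1$ \cite{KP26}. The related problem of compactness of Hecke operators for $PGL_2$ is the subject of \cite{Co26}.

Integrals of this kind are usually studied on a resolution of singularities, and their local constancy is usually proved by integrating vector fields. Neither method is available in characteristic $p$. In Section \ref{sect_decay} we replace the first by the valuative criterion for integral dependence, applied to functions obtained by Gaussian elimination. In Section \ref{sect_constancy} we replace the second by an algebraic family of modifications of a pair of bundles.

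\subsection{Author's note}

Several constructions below are borrowed. The chain of intersections of two degenerations of a vector bundle, used in Section \ref{sect_chain}, is the one which proves S-completeness of the stack of coherent sheaves in \cite{AHH23}. The scheme $M$ of Section \ref{sect_constancy} is a crude form of Drinfeld's compactification of the diagonal of $\Bun$, for which see \cite{Sc16}. The idea of modifying bundles at a point where such a degenerate structure has no defect comes from the proof of local acyclicity of Drinfeld's compactifications in \cite{BG02}. The results of these three papers are not used in the proofs.

\subsection{Notation}

Throughout, $F$ is a local field of characteristic $p>0$, with normalized absolute value $|\cdot|$ and residue field of order $q$. A variety is a separated $F$-scheme of finite type. The curve $C$ is smooth, projective, and geometrically connected, of genus $g\geq 2$. The group $G$ is split, connected, and semisimple, with Lie algebra $\fg$ and adjoint quotient $G_{ad}$. For a $G$-bundle $P$ and a representation $V$ we write $V_P$ for the associated vector bundle, and $\ad P:=\fg_P$. A Higgs field is a section of $(\ad P)^\vee\otimes\omega_C$. It is nilpotent if its value at the geometric generic point annihilates a Borel subalgebra.

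The prime $p$ is \emph{very good} if $p\nmid n+1$ for each factor of type $A_n$, $p>2$ for factors of types $B,C,D$, $p>3$ for exceptional factors, and $p>5$ for factors of type $E_8$. A split almost simple group has a representation with nondegenerate trace form if and only if the characteristic is very good \cite{Ga09}. In that case $\fg$ is also the Lie algebra of $G_{ad}$, so a direct sum over the simple factors of $G_{ad}$ gives such a representation of $G$. Adding $p$ copies of a faithful representation does not change the trace form. Thus when $p$ is very good we may, and do, fix a closed immersion
\[
G\hookrightarrow GL(V)\quad\text{such that }\tr(xy)\text{ is nondegenerate on }\fg.
\]
This form identifies nilpotent Higgs fields with nilpotent sections of $\ad P\otimes\omega_C$.

\section{The main theorem}\label{sect_main}

We begin by writing the orbital integral in coordinates. We then reduce the main theorem to two statements, which are proved independently of one another in Sections \ref{sect_decay} and \ref{sect_constancy}.

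\subsection{Orbital integrals in a presentation}

Fix an open substack $Z/H\subset\Bun$ as above, and a bi-invariant volume form $dh$ on $H$. This form identifies the pullback of the canonical bundle of $\Bun$ with $\omega_Z$. We let $P_z$ denote the bundle corresponding to a point $z$ of $Z$, and we set
\[
Y:=Z\times H,\qquad a(z,h):=z,\qquad b(z,h):=hz.
\]
Then $Y\simeq Z\times_{\Bun}Z$ parametrizes triples $(z,z',\phi)$, where $\phi:P_z\to P_{z'}$ is an isomorphism.

Let $U,U'\subset Z$ be irreducible affine open subvarieties with nowhere vanishing top forms $\theta,\theta'$. On $Y_0:=a^{-1}U\cap b^{-1}U'$ we have two volume forms and a unit,
\[
\Omega:=a^\ast\theta\wedge dh,\qquad \Omega':=b^\ast\theta'\wedge dh,\qquad J:=\Omega'/\Omega,
\]
and $(h^\ast\theta')(z)=J(z,h)\,\theta(z)$. By a partition of unity, every locally constant, compactly supported section of $|\omega_Z|^\kappa$ is a finite sum of sections $f|\theta'|^\kappa$, where $f$ is locally constant with compact support in some $U'(F)$. For $z\in U(F)$ we have
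\begin{equation}\label{eqn_orbital}
I(f|\theta'|^\kappa)(z)=\left(\int_{H(F)} f(hz)\,|J(z,h)|^\kappa\,|dh|\right)|\theta(z)|^\kappa.
\end{equation}

On a Deligne--Mumford open substack $Z^\circ/H$, integration of densities is characterized by the rule $\int_{Z^\circ/H} I(\alpha)=\int_{Z^\circ(F)}\alpha$ for densities $\alpha\geq 0$. For a half-density $\varphi$ we have $I(|\varphi|)^2=I(|\varphi|\cdot I(|\varphi|))$, so
\begin{equation}\label{eqn_unfold}
\int_{Z^\circ/H}|I(\varphi)|^2\leq\int_{Z(F)}|\varphi|\cdot I(|\varphi|).
\end{equation}

\subsection{Statement and proof of the main theorem}

\begin{thm}\label{thm_main}
Assume that $p$ is very good for $G$, and let $\varphi$ be a locally constant, compactly supported section of $|\omega_Z|^\kappa$ on $Z(F)$.
\begin{enumerate}
\item If $\kappa=1/2$, then $\int_{Z(F)}|\varphi|\cdot I(|\varphi|)<\infty$.
\item If $\op{Re}\kappa\geq 1/2$ and $P_{z_0}$ is very stable, then $I(\varphi)$ converges absolutely and is locally constant in a neighborhood of $z_0\in Z(F)$.
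\end{enumerate}
\end{thm}

In view of \eqref{eqn_unfold}, this implies Theorem \ref{thm_prelim}. Its two ingredients are the following.

\begin{thm}[integrability]\label{thm_decay}
Assume that $p$ is very good for $G$. For all compact subsets $\Gamma\subset U(F)$ and $\Gamma'\subset U'(F)$,
\[
\int_{a^{-1}\Gamma\,\cap\, b^{-1}\Gamma'}|\Omega|^{1/2}|\Omega'|^{1/2}<\infty.
\]
\end{thm}

\begin{thm}[constancy]\label{thm_constancy}
Let $z_0\in U(F)$ be such that $P_{z_0}$ is very stable, and let $f$ be a locally constant function with compact support $\Gamma'\subset U'(F)$. For every $z$ in some neighborhood of $z_0$ there is a bijection
\[
\{h\in H(F)\mid hz_0\in\Gamma'\}\to\{h\in H(F)\mid hz\in\Gamma'\}
\]
which preserves Haar measure, and which takes the functions $f(hz_0)$ and $|J(z_0,h)|$ to the functions $f(hz)$ and $|J(z,h)|$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_main}]
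Because $|\Omega|^{1/2}|\Omega'|^{1/2}=|J|^{1/2}|\theta|\,|dh|$, claim (1) follows from Theorem \ref{thm_decay} and \eqref{eqn_orbital}.

For (2) we may assume that $\varphi=f|\theta'|^\kappa$. Let $\Gamma'$ be the support of $f$, which is compact and open, and let
\[
\iota(z):=\int_{hz\in\Gamma'}|J(z,h)|^{1/2}\,|dh|\;\in[0,\infty].
\]
By Theorem \ref{thm_constancy}, $\iota$ is constant on a compact neighborhood of $z_0$. By Theorem \ref{thm_decay} it is integrable on that neighborhood, so $\iota(z_0)<\infty$.

Choose a compact open subgroup $H_0\subset H(F)$ which preserves $\Gamma'$ and the density $|\theta'|$ on $\Gamma'$. If $hz_0\in\Gamma'$, then $|J(z_0,\cdot)|$ is constant on $H_0h$, and therefore $|J(z_0,h)|^{1/2}\op{vol}(H_0)\leq\iota(z_0)$. Thus $|J(z_0,\cdot)|$ is bounded on the domain of integration, and \eqref{eqn_orbital} converges absolutely at $z_0$ whenever $\op{Re}\kappa\geq 1/2$. By Theorem \ref{thm_constancy} the integral in \eqref{eqn_orbital} converges absolutely, to the same value, at all $z$ near $z_0$.
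\end{proof}

\section{Two degenerations of a $G$-bundle}\label{sect_decay}

In this section $p$ is very good, and we prove Theorem \ref{thm_decay}. The argument has three steps.

We first show that convergence follows from an inequality at every discrete valuation of the function field of $Y_0$ for which $a$ and $b$ have limits. Such a valuation gives two $G$-bundles over a discrete valuation ring with the same generic fiber, and the inequality concerns a lattice of first order deformations of this pair. We then show that these deformations are controlled by a sheaf $\fm$, which is slightly larger than the sum of the two adjoint bundles. Finally we compute with Riemann--Roch. This gives \eqref{eqn_width}, up to corrections at the finitely many points where the relative position of the two bundles jumps. The corrections have the favorable sign because $\fm$ is isotropic for a perfect pairing.

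\subsection{A valuative criterion for integrability}

Let $X$ be a smooth irreducible variety of dimension $D$, with function field $K$. Let $f_1,\ldots,f_m$ be regular functions and $\tau_1,\ldots,\tau_n$ units on $X$, with $n\geq 1$, whose differentials span $\Omega^1_{K/F}$.

\begin{defn}
A discrete valuation ring $R$ with fraction field $K$ is \emph{admissible} if it contains $F[f_1,\ldots,f_m]$. We let $v$ denote its valuation, and we define the $R$-lattice
\[
\Theta_R:=\{\xi\in\op{Der}_F(K)\mid \xi(f_i)\in R\text{ and }\xi(\tau_j)\in\tau_jR\text{ for all }i,j\}.
\]
For a nonzero top form $\Omega$ and any $R$-lattice $\Theta\subset\op{Der}_F(K)$ with basis $\xi_1,\ldots,\xi_D$, we set $\ord(\Omega,\Theta):=v(\Omega(\xi_1,\ldots,\xi_D))$.
\end{defn}

\begin{lem}\label{lem_criterion}
Let $\Omega,\Omega'$ be volume forms on $X$. Assume that there is an $\epsilon_0>0$ such that for every admissible $R$,
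\begin{equation}\label{eqn_criterion}
\ord(\Omega,\Theta_R)+\ord(\Omega',\Theta_R)\geq\epsilon_0\max_j|v(\tau_j)|.
\end{equation}
Then $|\Omega|^{1/2}|\Omega'|^{1/2}$ is integrable on any measurable subset of $X(F)$ on which the $f_i$ are bounded.
\end{lem}

\begin{proof}
Consider the finite set of nonzero top forms $\eta$ which are wedge products of forms $df_i$ and $d\tau_j/\tau_j$. A proper closed subvariety has measure zero, so we may assume that every $\eta$ is nowhere vanishing. It suffices to fix one of these forms, $\eta_0$, and to integrate over a set $\Sigma$ on which the $f_i$ are bounded and $|\eta/\eta_0|\leq 1$ for all $\eta$.

Let $B\subset\cO(X)$ be the $F$-algebra generated by the $f_i$ and the ratios $\eta/\eta_0$, and let $R\supset B$ be a discrete valuation ring with fraction field $K$. The forms $df_i$ and $d\tau_j/\tau_j$ generate the dual of $\Theta_R$, so $\eta_0$ generates its determinant. Hence the left side of \eqref{eqn_criterion} is the valuation of the function $u:=\Omega\Omega'/\eta_0^2$. If $e\geq 1/\epsilon_0$ is an integer, it follows that $u^e\tau_j^{\pm1}\in R$ for all $j$.

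An element $y\in K$ which lies in every such $R$ is integral over $B$. Indeed, otherwise $1/y$ lies in a maximal ideal of the Noetherian ring $B[1/y]$, and the corresponding local ring is dominated by a discrete valuation ring of $K$ \cite[II, 7.1.7]{EGA}. Every element of $B$ is bounded on $\Sigma$, so every regular function which is integral over $B$ is bounded on $\Sigma$. Thus there is a constant $c$ such that on the subset $\Sigma_{\nu}\subset\Sigma$ where $|\tau_j|=q^{\nu_j}$ for all $j$, we have
\[
|\Omega|^{1/2}|\Omega'|^{1/2}\leq c\,q^{-\max_j|\nu_j|/2e}\,|\eta_0|.
\]
The functions appearing in $\eta_0$ define an \'etale map $X\to\bA^{D-s}\times\Gm^s$, whose fibers have bounded cardinality, and $\eta_0$ is the pullback of the invariant volume form. The image of $\Sigma_\nu$ lies in the product of a fixed bounded set and a coset of $(\cO_F^\times)^s$. By change of variables, $\int_{\Sigma_\nu}|\eta_0|$ is bounded independently of $\nu$. The sum over $\nu\in\bZ^n$ therefore converges.
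\end{proof}

\subsection{The chain of intersections and an isotropy lemma}\label{sect_chain}

Let $R\supset F$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$, and residue field $k$. Let $P$ and $P'$ be $G$-bundles on the regular surface $C_R$ whose restrictions to $C_K$ are identified. We regard $E:=V_P$ and $E':=V_{P'}$ as subsheaves of $E[1/\pi]$. Likewise we regard $\fg_0:=\ad P$ and $\fg_1:=\ad P'$ as subsheaves of $\fg_0[1/\pi]\subset\End(E)[1/\pi]$, where $\End$ denotes the sheaf of endomorphisms.

Let $d\geq 0$ be the least integer with $\pi^dE\subset E'\subset\pi^{-d}E$, and define
\[
E_j:=E\cap\pi^jE',\qquad -d\leq j\leq d.
\]
These sheaves are reflexive, hence locally free. We have $E_{-d}=E$, $E_d=\pi^dE'$, and $\pi E_j\subset E_{j+1}\subset E_j$. There are inclusions
\begin{equation}\label{eqn_steps}
E_j/E_{j+1}\hookrightarrow E'/\pi E'\qquad\text{and}\qquad E_{j+1}/\pi E_j\hookrightarrow E/\pi E,
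\end{equation}
the first of which is induced by $\pi^{-j}$.

\begin{defn}
Let $\fM\subset\End(E)[1/\pi]$ be the sheaf of endomorphisms $c$ such that $c(E_j)\subset E+\pi^jE'$ for all $j$, and let $\fm:=\fM\cap\fg_0[1/\pi]$.
\end{defn}

These sheaves are coherent, and $\fm$ contains $\fg_0+\fg_1$. Let $\fk:=\fg_0\cap\fg_1$, which is locally free, and let $\fs\subset\fg_0[1/\pi]$ be its dual under the trace form. Both $\fg_0$ and $\fg_1$ are self-dual, so $\fg_0+\fg_1\subset\fs$, with equality in codimension one. The quotient $Q:=\fs/(\fg_0+\fg_1)$ therefore has finite length.

Let $\ell$ be the length of $\fg_0/\fk$ at the generic point of $C_k$. For a coherent sheaf killed by a power of $\pi$, we let $\chi$ denote the alternating sum of the lengths of its cohomology groups as $R$-modules.

\begin{prop}\label{prop_euler}
The sheaf $\fm/(\fg_0+\fg_1)$ has finite length, and
\[
-\chi(\fm/\fg_0)-\chi(\fm/\fg_1)\geq(2g-2)\,\ell.
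\]
\end{prop}

The proof requires two local lemmas. Fix a closed point of $C_R$, with local ring $A$ and maximal ideal $(\pi,\zeta)$. In both lemmas we replace all sheaves by their stalks at this point.

\begin{lem}\label{lem_sum}
$\fM\subset\sum_j\End(E_j)$.
\end{lem}

\begin{proof}
This is clear if $d=0$, so assume $d>0$ and let $c\in\fM$. Because $E_j$ is free, we can write $c=\alpha_j+\beta_j$ with $\alpha_j(E_j)\subset E$ and $\beta_j(E_j)\subset\pi^jE'$. We may take $\alpha_{-d}=0$ and $\alpha_d=c$. Then $c$ is the sum of the endomorphisms
\[
\gamma_j:=\alpha_{j+1}-\alpha_j=\beta_j-\beta_{j+1}.
\]
Comparing the two expressions shows that $\gamma_j(E_{j+1})\subset E_j$ and $\gamma_j(\pi E_j)\subset E_{j+1}$.

By \eqref{eqn_steps}, $E_j/E_{j+1}$ is free over the discrete valuation ring $A/\pi$. Hence there is a decomposition $E_j=L\oplus L'$ with $E_{j+1}=\pi L\oplus L'$. We then have $\gamma_j(L')\subset L\oplus L'$ and $\gamma_j(L)\subset L\oplus\pi^{-1}L'$. The block $L\to\pi^{-1}L'$ of $\gamma_j$ lies in $\End(E_{j+1})$, and the other three blocks lie in $\End(E_j)$.
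\end{proof}

\begin{lem}[isotropy]\label{lem_isotropy}
We have $\fm\subset\fs$, and the length of $\fm/(\fg_0+\fg_1)$ is at most half the length of $Q$.
\end{lem}

\begin{proof}
Let $\Delta:=A[1/\pi\zeta]/(A[1/\pi]+A[1/\zeta])$. This is the injective hull of the residue field of $A$, so $\op{Hom}_A(-,\Delta)$ preserves lengths. Let $\fS$ be the module of those $c\in\End(E)[1/\pi]$ which can be written as
\[
c=c_0+c_1,\qquad c_0\in\End(E)[1/\zeta],\quad c_1\in\End(E')[1/\zeta].
\]
For $c,c'\in\fS$ the elements $\tr(cc')$, $\tr(c_0c_0')$, and $\tr(c_1c_1')$ vanish in $\Delta$. It follows that in $\Delta$ we have
\[
\langle c,c'\rangle:=\tr(c_0c')=-\tr(c_1c')=-\tr(c\,c_0').
\]
The pairing is thus independent of the decompositions, and it is skew symmetric. It vanishes when either argument lies in $\End(E)+\End(E')$.

We claim that $\fM\subset\fS$ and $\langle\fM,\fM\rangle=0$. By Lemma \ref{lem_sum} and skew symmetry, it suffices to consider $c\in\End(E_i)$ and $c'\in\End(E_j)$ with $i\leq j$. The ring $A[1/\zeta]$ is a principal ideal domain, so $E[1/\zeta]$ has a basis $e_r$ such that the $\pi^{-d_r}e_r$ form a basis of $E'[1/\zeta]$, for some integers $d_r$. An endomorphism preserves $E_j[1/\zeta]$ if and only if, for all $r,s$, the coefficient of $e_s$ in the image of $e_r$ is divisible by $\pi^{\nu_{sr}(j)}$, where
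\[
\nu_{sr}(j):=\max(0,j-d_s)-\max(0,j-d_r).
\]
If $d_r\geq d_s$, then $\nu_{sr}\geq 0$. If $d_r<d_s$, then $\nu_{sr}$ is a nonincreasing function of $j$. Let $c_0$ consist of the matrix entries of $c$ of the first kind, and $c_1$ of those of the second kind. Then $c_0$ preserves $E[1/\zeta]$, while $c_1$ preserves both $E_j[1/\zeta]$ and $E'[1/\zeta]$. Hence $c\in\fS$, and $\langle c,c'\rangle=-\tr(c_1c')=0$ in $\Delta$. This proves the claim.

The orthogonal projection $\End(V)\to\fg$ is $G$-equivariant. Applying it to a decomposition of $c\in\fm$ shows that $c\in\fg_0[1/\zeta]+\fg_1[1/\zeta]$. Hence $\fm\subset\fs[1/\zeta]\cap\fs[1/\pi]=\fs$.

We have $\fs\subset\fS$, and the pairing descends to $Q$. We check that it is nondegenerate there. Let $c\in\fs$ be orthogonal to $\fs$, and write $c=c_0+c_1$ with $c_i\in\fg_i[1/\zeta]$. Because $\fs$ and $\fk$ are dual free modules, the hypothesis says that $c_0\in\fk[1/\pi]+\fk[1/\zeta]$. After moving the second summand into $c_1$, we have $c_i\in\fg_i[1/\zeta]\cap\fg_i[1/\pi]=\fg_i$ for $i=0,1$. Thus $c$ vanishes in $Q$. It follows that the isotropic submodule $Q':=\fm/(\fg_0+\fg_1)$ embeds in $\op{Hom}_A(Q/Q',\Delta)$, which gives the bound on its length.
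\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_euler}]
Let $\delta$ and $\delta'$ be the $R$-lengths of the spaces of sections of $Q$ and of $\fm/(\fg_0+\fg_1)$. By Lemma \ref{lem_isotropy} we have $2\delta'\leq\delta<\infty$.

The sheaf $\cT:=\fg_0/\fk\simeq(\fg_0+\fg_1)/\fg_1$ has a two term locally free resolution, so it has no nonzero subsheaf of finite length. The kernels of the powers of $\pi$ therefore filter $\cT$ with quotients which are vector bundles on $C_k$, of total rank $\ell$. Dualizing the resolution gives $\fs/\fg_0\simeq\mathcal{E}xt^1(\cT,\cO_{C_R})$, and this sheaf is filtered by the duals of the same vector bundles. By Riemann--Roch,
\[
\chi(\cT)+\chi(\fs/\fg_0)=(2-2g)\,\ell.
\]
Finally $\chi(\fm/\fg_1)=\chi(\cT)+\delta'$ and $\chi(\fm/\fg_0)=\chi(\fs/\fg_0)-(\delta-\delta')$. Their sum is $(2-2g)\ell+2\delta'-\delta\leq(2-2g)\ell$.
\end{proof}

\begin{lem}\label{lem_cartan}
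There is an $\epsilon_1>0$, depending only on $G$ and $V$, such that $\ell\geq\epsilon_1d$.
\end{lem}

\begin{proof}
Both integers can be computed at the generic point of $C_k$. Over the completed strict henselization of the local ring at that point both bundles are trivial, and by the Cartan decomposition they differ by $\mu(\pi)$ for a dominant cocharacter $\mu$. Then $\ell=\sum_{\alpha>0}\langle\alpha,\mu\rangle$, and $d$ is the maximum of $|\langle\lambda,\mu\rangle|$ over the weights $\lambda$ of $V$. The claim follows because the roots span the rational weight space.
\end{proof}

\subsection{A lattice of first order deformations}\label{sect_lattice}

Now let $K$ be the function field of $Y_0$, and assume that $a$ and $b$ extend to points $z\in U(R)$ and $z'\in U'(R)$. We apply the previous subsection to $P=P_z$ and $P'=P_{z'}$.

Cover $C$ by two affine open subsets, and let $\partial:\check C^0(-)\to\check C^1(-)$ be the resulting \v{C}ech complex on $C_R$. Let $\Theta_z$ and $\Theta_{z'}$ be the pullbacks of the tangent bundle of $Z$ along $z$ and $z'$, regarded as free $R$-modules. Trivializing the first order deformations of $P$ and $P'$ on each affine open set gives linear Kodaira--Spencer maps $\op{ks}:\Theta_z\to\check C^1(\fg_0)$ and $\op{ks}':\Theta_{z'}\to\check C^1(\fg_1)$. The tangent space of $Y=Z\times_{\Bun}Z$ at its $K$-point is
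\[
\op{Der}_F(K)=\left\{(u,u',c)\in\left(\Theta_z\oplus\Theta_{z'}\oplus\check C^0(\fg_0)\right)[1/\pi]\;\middle|\;\op{ks}(u)-\op{ks}'(u')=\partial c\right\}.
\]
Here $1+\varepsilon c$ is the deformation of the isomorphism $P_K\simeq P'_K$ over the dual numbers $K[\varepsilon]$, written in the chosen trivializations. We define
\[
\Theta_\fm:=\{(u,u',c)\in\op{Der}_F(K)\mid u\in\Theta_z,\ u'\in\Theta_{z'},\ c\in\check C^0(\fm)\}.
\]

\begin{lem}\label{lem_orders}
$\Theta_\fm$ is a lattice, $\ord(\Omega,\Theta_\fm)=-\chi(\fm/\fg_1)$, and $\ord(\Omega',\Theta_\fm)=-\chi(\fm/\fg_0)$.
\end{lem}

\begin{proof}
Consider the following complexes $\cA\subset\cB\subset\cC$, placed in degrees $0$ and $1$:
\begin{align*}
\cA&:=[\Theta_{z'}\oplus\check C^0(\fg_1)\to\check C^1(\fg_1)],\\
\cB&:=[\Theta_{z'}\oplus\check C^0(\fm)\to\check C^1(\fm)],\\
\cC&:=[\Theta_z\oplus\Theta_{z'}\oplus\check C^0(\fm)\to\check C^1(\fm)].
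\end{align*}
The first is the relative tangent complex of the $H$-torsor $Z\to Z/H$ at $z'$. Thus $H^1(\cA)=0$ and $H^0(\cA)=\fh\otimes R$, where $\fh$ is the Lie algebra of $H$. The same holds at $z$, so the image of the differential of $\cC$ contains $\check C^1(\fg_0+\fg_1)$. Hence $H^1(\cC)$ is a quotient of $H^1(\fm/(\fg_0+\fg_1))$, which vanishes because this sheaf has finite length. As $H^0(\cC)=\Theta_\fm$, and $\cB/\cA$ is the \v{C}ech complex of $\fm/\fg_1$, we obtain exact sequences
\begin{gather*}
0\to\fh\otimes R\to H^0(\cB)\to H^0(\fm/\fg_1)\to 0,\\
0\to H^0(\cB)\to\Theta_\fm\xrightarrow{da}\Theta_z\to H^1(\fm/\fg_1)\to 0.
\end{gather*}
In particular $\Theta_\fm$ is a lattice. The form $\theta$ generates the dual of $\det\Theta_z$. The submodule $\fh\otimes R\subset\ker(da)$ is spanned by invariant vector fields on $H$, so $dh$ generates the dual of its determinant. Therefore $\ord(\Omega,\Theta_\fm)$ is the length of $H^1(\fm/\fg_1)$ minus the length of $H^0(\fm/\fg_1)$. The formula for $\Omega'$ follows by the symmetry $(z,h)\mapsto(hz,h^{-1})$.
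\end{proof}

\subsection{Proof of integrability}

It remains to find finitely many functions, independent of $R$, which force a derivation to lie in $\Theta_\fm$. This is possible because the bundles $E_j$ form a bounded family.

\begin{lem}\label{lem_bounded}
There is a line bundle $\cL$ on $C$, depending only on $Z$ and $V$, such that $E_j\otimes\cL$ is globally generated for all $R$, all $z,z'\in Z(R)$ as above, and all $j$. Moreover $V_{P_y}\otimes\cL$ is globally generated and has no higher cohomology for every field valued point $y$ of $Z$.
\end{lem}

\begin{proof}
Because $Z$ has finite type, there is a $\beta\geq 0$ which bounds the slopes of all subsheaves of $V_{P_y}$, for all geometric points $y$. By \eqref{eqn_steps}, the same bound holds for the geometric special fiber of $E_j$. That bundle has degree $0$, so its nonzero quotient bundles have slope at least $-\beta\dim V$. If $\deg\cL>\beta\dim V+2g-1$, then by Serre duality its twist by $\cL$ is globally generated and has no $H^1$. The same applies to $V_{P_y}$. The claim over $R$ follows from cohomology and base change.
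\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_decay}]
The spaces $H^0(C,V_{P_z}\otimes\cL)$ form a vector bundle on $Z$, say of rank $n$. The statement is local on $U$ and $U'$, so we may assume that this bundle is trivialized on both. The universal isomorphism then has a matrix $\Phi:Y_0\to GL_n$.

Gaussian elimination, with a pivot of maximal absolute value at each step, writes any element of $GL_n(F)$ as
\begin{equation}\label{eqn_gauss}
w\,u^-\,\tau\,u^+\,w',
\end{equation}
where $w,w'$ are permutation matrices, $\tau$ is diagonal, and $u^-,u^+$ are lower and upper unitriangular with entries in $\cO_F$. Fix $w$ and $w'$, and let $X\subset Y_0$ be the open subvariety on which $w^{-1}\Phi\,w'^{-1}$ lies in the big cell. We may assume $X\neq\emptyset$. On $X$ the matrix $\Phi$ has a unique factorization \eqref{eqn_gauss}, in which the entries of $u^\pm$ are regular functions and the entries $\tau_1,\ldots,\tau_n$ of $\tau$ are units. Let the $f_i$ be the entries of $u^\pm$, together with the pullbacks of generators of $\cO(U)$ and $\cO(U')$. There are finitely many pairs $(w,w')$, so it suffices to prove integrability on a subset of $X(F)$ where the $f_i$ are bounded.

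The differentials of the $f_i$ and $\tau_j$ span $\Omega^1_{K/F}$. Indeed, a derivation which kills all of these functions is an infinitesimal automorphism of the bundle which acts trivially on the sections of a globally generated twist of $E$, so it vanishes. We may therefore apply Lemma \ref{lem_criterion}.

Let $R$ be admissible. We are then in the setting of Section \ref{sect_lattice}, and we claim that $\Theta_R\subset\Theta_\fm$. Let $\xi=(u,u',c)\in\Theta_R$. Then $u\in\Theta_z$ and $u'\in\Theta_{z'}$, so the corresponding deformations $E_\varepsilon$ and $E'_\varepsilon$ are defined over $R[\varepsilon]$. Let $\Lambda_\varepsilon$ and $\Lambda'_\varepsilon$ be the free $R[\varepsilon]$-modules of sections of $E_\varepsilon\otimes\cL$ and $E'_\varepsilon\otimes\cL$. The deformed isomorphism $\phi_\varepsilon$ has matrix
\[
w\,(u^-+\varepsilon\xi u^-)\cdot\tau\cdot(1+\varepsilon\,\tau^{-1}\xi\tau)\,(u^++\varepsilon\xi u^+)\,w'.
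\]
Every factor other than $\tau$ lies in $GL_n(R[\varepsilon])$. Hence in suitable bases of $\Lambda_\varepsilon$ and $\Lambda'_\varepsilon$, the matrix of $\phi_\varepsilon$ is the diagonal matrix $\tau$, which does not involve $\varepsilon$. It follows that every section $\sigma$ of $E_j\otimes\cL$ lifts to a section $\sigma_\varepsilon\in\Lambda_\varepsilon$ with $\phi_\varepsilon(\sigma_\varepsilon)\in\pi^j\Lambda'_\varepsilon$.

On either affine open set we can write $\sigma_\varepsilon=\sigma+\varepsilon y$, with $y$ a section of $E\otimes\cL$. Then $\phi_\varepsilon(\sigma_\varepsilon)=\sigma+\varepsilon(y+c\sigma)$, so $c\sigma$ is a section of $(E+\pi^jE')\otimes\cL$. By Lemma \ref{lem_bounded} the sections $\sigma$ generate $E_j\otimes\cL$. Thus $c\in\check C^0(\fm)$, as claimed.

Combining the claim with Lemma \ref{lem_orders}, Proposition \ref{prop_euler}, and Lemma \ref{lem_cartan} gives
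\[
\ord(\Omega,\Theta_R)+\ord(\Omega',\Theta_R)\geq-\chi(\fm/\fg_1)-\chi(\fm/\fg_0)\geq(2g-2)\,\ell\geq(2g-2)\,\epsilon_1d.
\]
The matrices $\pi^d\Phi^{\pm1}$ have entries in $R$, and $u^\pm\in GL_n(R)$, so $|v(\tau_j)|\leq d$ for all $j$. This verifies \eqref{eqn_criterion}.
\end{proof}

\begin{rem}\label{rem_SL}
The hypothesis on $p$ was used only in Proposition \ref{prop_euler}. For $G=SL(V)$ that proposition holds in every characteristic. Its proof applies to $GL(V)$, whose trace form is always nondegenerate. By Lemma \ref{lem_sum} the trace maps $\fM$ into $\cO_{C_R}$, and it maps $\End(E)$ and $\End(E')$ onto $\cO_{C_R}$. Hence $\fm/\fg_0\simeq\fM/\End(E)$ and $\fm/\fg_1\simeq\fM/\End(E')$. Moreover the endomorphism $c_1$ constructed in the proof of Lemma \ref{lem_isotropy} has trace zero, so $\fm/(\fg_0+\fg_1)$ has finite length. Thus Theorem \ref{thm_main} holds for $SL_n$ and all $p$.
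\end{rem}

\section{Local triviality over the very stable locus}\label{sect_constancy}

In this section $p$ is arbitrary, and we prove Theorem \ref{thm_constancy}. We compactify $Y$ over $Z\times Z$, and we show that near the fiber over a very stable point the compactification is, \'etale locally, a constant family over the first factor. We will not need to know anything about its singularities.

\subsection{A compactification of the diagonal}

Fix a split maximal torus $T$ and opposite Borel subgroups $B^\pm=TU^\pm$ of $G$. Embed $T_{ad}$ in $\bA^l$ by the inverses of the simple roots. Conjugation $(t,n)\mapsto tnt^{-1}$ extends to a morphism $\bA^l\times B^-\to B^-$, which we denote $(t,n)\mapsto{}^tn$.

We use the following properties of the wonderful compactification $\bar G$ of $G_{ad}$ (see \cite{DS99} and \cite[\S 6.1]{BrK05}). There is a representation $W$ of $G_{ad}$ such that $G_{ad}$ is a closed subgroup of $PGL(W)$ and $\bar G$ is its closure in $\bP(\End W)$. For instance, one can take a tensor power of the Steinberg module on which the center acts trivially. If $\lambda$ is the highest weight of $W$, then $t\mapsto\lambda(t)^{-1}t$ extends to a morphism $\gamma:\bA^l\to\End(W)\setminus 0$. The map
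\[
U^-\times\bA^l\times U^+\to\bar G,\qquad(u^-,t,u^+)\mapsto u^-\gamma(t)u^+,
\]
is an open immersion, and the $G\times G$-translates of its image, the \emph{big cell}, cover $\bar G$. By continuity,
\begin{equation}\label{eqn_commute}
\gamma(t)\,n={}^tn\;\gamma(t)\qquad\text{for }n\in B^-.
\end{equation}

\begin{defn}
Let $M$ be the scheme of triples $(z,z',\phi)$, where $z,z'\in Z$ and $\phi:W_{P_z}\to W_{P_{z'}}$ is a nonzero homomorphism, taken up to scalars, whose values in local trivializations lie in the affine cone over $\bar G$.
\end{defn}

The scheme $M$ is closed in the projectivization of the linear scheme of homomorphisms, so the projection $(a,b):M\to Z\times Z$ is proper. The function $\det\phi$ is constant along $C$. The open subscheme $M^\circ$ on which it does not vanish parametrizes isomorphisms of the associated $G_{ad}$-bundles, because the invertible part of the cone is $\Gm\times G_{ad}$.

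The natural map $Y\to M^\circ$ is finite. It is affine, as $Y$ is affine over $Z\times Z$. It satisfies the valuative criterion for properness, as $G\to G_{ad}$ is finite and $C_R$ is normal for a discrete valuation ring $R$.

Fix $z_0\in U(F)$ with $P_{z_0}$ very stable, and let $M_{z_0}$ and $Y_{z_0}\simeq H$ be the fibers of $a$ over $z_0$.

\begin{prop}\label{prop_trivial}
For every $m\in M_{z_0}(F)$ there is a variety $\cN$ with a point $o\in\cN(F)$, and there are morphisms $r:\cN\to M_{z_0}$ and $\psi:\cN\to M$ sending $o$ to $m$, such that:
\begin{enumerate}
\item $\psi:\cN\to M$ and $(r,a\psi):\cN\to M_{z_0}\times Z$ are \'etale;
\item $\psi=r$ on the fiber of $a\psi$ over $z_0$;
\item there is an isomorphism $r^\ast Y_{z_0}\simeq\psi^\ast Y$ over $\cN$ which is the identity on this fiber.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(P,P',\phi)$ be the bundles and the homomorphism corresponding to $m$.

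\medskip
\noindent\emph{Step 1: a point of the curve.} The smooth variety $P\times_CP'$ has a point over a finite separable extension $F'$ of $F$, and the image of its $F'$-points is open in $C(F')$. The points defined over proper intermediate fields, and the zeros of $\phi$, form a nowhere dense set. Hence there is a closed point $x\in C$ with residue field $F'$ at which both bundles are trivial and $\phi(x)\neq 0$. Because $G(F')$ is Zariski dense in $G$, we can trivialize $P$ and $P'$ over the henselization of $\cO_{C,x}$ in such a way that $\phi(x)$ lies over the big cell.

Using this trivialization, taking principal parts at $x$ gives a linear map
\[
F(C)\otimes\fb^-\to H^1(C,\ad P),
\]
where $\fb^-$ is the Lie algebra of $B^-$. This map is surjective. By Serre duality, a functional which kills its image is a Higgs field $\vartheta$ such that $\tr_{F'/F}\op{Res}_x(y\langle\vartheta,X\rangle)=0$ for all $y\in F(C)$ and $X\in\fb^-$. Then $\vartheta$ annihilates $\fb^-$, so it is nilpotent, and it vanishes because $P$ is very stable.

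Choose elements $y_iX_i$, for $1\leq i\leq e$, whose images span $H^1(C,\ad P)$, such that each $X_i$ is a root vector or the derivative of a cocharacter $\mu_i$ of $T$. Let $n_i(s)$ be the corresponding root subgroup in the first case, and $\mu_i(1+s)$ in the second. With $s_1,\ldots,s_e$ the coordinates on $\bA^e$, set
\[
n:=n_1(s_1y_1)\cdots n_e(s_ey_e).
\]

\medskip
\noindent\emph{Step 2: regluing.} Let $A$ be the henselization of the local ring of $M_{z_0}\times\bA^e\times H$ at $(m,0,1)$. We continue to write $(P,P',\phi)$ for the triple over $C_A$ pulled back from $M_{z_0}$. Let $\cO$ be the henselization of the local ring of $C_A$ at $x$, and lift the trivializations of Step 1 to $\cO$. Because $\cO$ is local, $\phi$ maps all of $\Spec\cO$ to the big cell. After changing the trivializations by elements of $U^\pm(\cO)$, we have
\begin{equation}\label{eqn_normal_form}
\phi=\rho\,\gamma(t),\qquad\rho\in\cO^\times,\quad t\in\bA^l(\cO).
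\end{equation}
We may assume that the trivializations of Step 1 were already normalized in this way, before the $y_iX_i$ were chosen.

Let $\zeta$ be a uniformizer at $x$, let $k_0$ be such that every $\zeta^{k_0}y_i$ is regular at $x$, and let $\varpi:=\zeta\prod_i\zeta^{k_0}(1+s_iy_i)$. Then $n\in B^-(\cO[1/\varpi])$. On the closed fiber $\varpi$ is a power of $\zeta$. As $A$ is henselian, $\cO/\varpi$ is finite over $A$ and defines a relative effective divisor $D\subset C_A$. By \'etale descent, a bundle on $C_A$ is the same as a pair of bundles on $C_A\setminus D$ and $\Spec\cO$, together with an identification over $\cO[1/\varpi]$.

Let $\sigma,\sigma'$ be the trivializations in \eqref{eqn_normal_form}. Define $P_n$ and $P'_n$ to agree with $P$ and $P'$ away from $D$, and to be trivialized over $\cO$ by $\sigma\cdot n$ and $\sigma'\cdot{}^tn$. By \eqref{eqn_commute}, $\phi$ has the same expression \eqref{eqn_normal_form} in the new trivializations. Hence it extends to a homomorphism $\phi_n:W_{P_n}\to W_{P'_n}$ with values in the cone over $\bar G$.

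Where $s=0$ we have $n=1$, and nothing has changed. Because $A$ is local, $P_n$ and $P'_n$ lie in $Z/H$, and they lift to points $z_n,z'_n\in Z(A)$ which extend the given points over $s=0$. Let $h\in H(A)$ be the tautological point. We obtain a morphism
\[
\psi:=(hz_n,z'_n,\phi_n):\Spec A\to M.
\]

Over any $A$-scheme, $\phi$ is invertible if and only if $\phi_n$ is. In that case a lift of $\phi$ to an isomorphism of $G$-bundles is given over $\cO$ by a point $\hat t$ of $T$ lying over $t$. We have $\hat t\,n={}^tn\,\hat t$, so the lifts of $\phi$ and of $\phi_n$ correspond bijectively. Thus the pullback of $Y_{z_0}$ to $\Spec A$ is isomorphic to $\psi^\ast Y$.

\medskip
\noindent\emph{Step 3: a transversal slice.} The differential of $a\psi$ along $\{m\}\times\bA^e\times H$ surjects onto $T_{z_0}Z$. Indeed, $\fh$ maps onto the kernel of $T_{z_0}Z\to H^1(C,\ad P)$, and $\partial/\partial s_i$ maps, up to sign, to the class of $y_iX_i$. Choose a smooth locally closed subvariety $S\subset\bA^e\times H$ through $(0,1)$ on which this differential is bijective. Restricting to $S$ and spreading out, we obtain an \'etale neighborhood $(\cN,o)$ of $(m,0,1)$ in $M_{z_0}\times S$, with its projection $r$ to $M_{z_0}$, a morphism $\psi:\cN\to M$, and an isomorphism $r^\ast Y_{z_0}\simeq\psi^\ast Y$. On the preimage $\cN_0$ of $(0,1)$ we have $\psi=r$, and the isomorphism is the identity.

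The map $(r,a\psi)$ is a morphism of smooth $M_{z_0}$-schemes whose relative differential is bijective at $o$, so it is \'etale at $o$. The fiber of $a\psi$ over $z_0$ and its closed subscheme $\cN_0$ are then both \'etale over $M_{z_0}$, so they agree near $o$. Moreover $\cN$ is flat over $Z$ near $o$, and $\psi$ is a $Z$-morphism which is \'etale on the fiber over $z_0$. By the fiberwise criterion for flatness \cite[IV, 11.3.10]{EGA}, $\psi$ is \'etale at $o$. Shrinking $\cN$ completes the proof.
\end{proof}

\subsection{Comparison of measures}

Let $m\in M_{z_0}(F)$ with $b(m)\in U'(F)$, and let $\cN$ be as in Proposition \ref{prop_trivial}. Shrink $\cN$ so that $r$ and $\psi$ map into the preimage of $U\times U'$. The scheme $\cN^\circ:=r^\ast Y_{z_0}\simeq\psi^\ast Y$ has \'etale $Z$-morphisms to $Y_{z_0}\times Z$ and to $Y$. Regarding $dh$ as a volume form relative to $Z$, we obtain two units
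\begin{equation}\label{eqn_units}
\psi^\ast dh/r^\ast dh\qquad\text{and}\qquad\psi^\ast J/r^\ast J
\end{equation}
on $\cN^\circ$. Both are equal to $1$ on the fiber over $z_0$.

\begin{lem}\label{lem_unit}
Let $u$ be a unit on $\cN^\circ$ which equals $1$ on the fiber over $z_0$. Then $|u|=1$ at all points of $\cN^\circ(F)$ which lie over a sufficiently small neighborhood of $o$ in $\cN(F)$.
\end{lem}

\begin{proof}
Let $\tilde M$ be the normalization of $M_{z_0}$ in $Y_{z_0}$. It is finite over $M_{z_0}$, and it contains $Y_{z_0}$ as a dense open subvariety. Then $\tilde\cN:=r^\ast\tilde M$ is finite over $\cN$ and \'etale over $\tilde M\times Z$, so it is normal. It contains $\cN^\circ$ as the preimage of $Y_{z_0}\times Z$.

Let $D'$ be a prime divisor in $\tilde\cN\setminus\cN^\circ$ which meets the fiber over $z_0$. It is a component of the preimage of $D\times Z$, for a prime divisor $D\subset\tilde M$. Its fiber over $z_0$ has dimension at least $\dim D$ and is quasi-finite over $D$, so it contains a point $w$ over the generic point of $D$. Let $y$ be a uniformizer of $\tilde M$ at that generic point. The local ring of $\tilde\cN$ at $w$ is regular, and $y$ is a prime element of it which defines the complement of $\cN^\circ$. Thus $u$ is the product of a power $y^i$ and a unit at $w$. Restricting to the fiber over $z_0$ shows that $i=0$.

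Hence $u$ has no zero or pole along any such $D'$. By normality it extends to a unit in a neighborhood of the fiber of $\tilde\cN$ over $z_0$, and by density it equals $1$ on that fiber. The claim follows because $\tilde\cN(F)\to\cN(F)$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_constancy}]
The set $\Sigma:=M_{z_0}(F)\cap b^{-1}(\Gamma')$ is compact. \'Etale morphisms are local homeomorphisms on $F$-points. Proposition \ref{prop_trivial} therefore gives, for each $m\in\Sigma$, compact open neighborhoods $O\subset\Sigma$ of $m$ and $O'\subset U(F)$ of $z_0$, and an open embedding
\[
\Psi:O\times O'\to M(F)
\]
over $O'$ which restricts to the inclusion on $O\times\{z_0\}$. We may assume that $f\circ b\circ\Psi$ is constant.

For $z\in O'$, part (3) of Proposition \ref{prop_trivial} gives an analytic isomorphism from the preimage of $O$ in $Y_{z_0}(F)$ to the preimage of $\Psi(O\times\{z\})$ in $Y_z(F)$. We apply Lemma \ref{lem_unit} to the two units \eqref{eqn_units}. After shrinking $O$ and $O'$, this isomorphism preserves $|dh|$ and $|J|$.

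These properties pass to compact open subsets of $O$, so we can partition $\Sigma$ into finitely many such sets $O_i$, with embeddings $\Psi_i$. For a sufficiently small common neighborhood $O'$, the compact open sets $\Psi_i(O_i\times O')$ are disjoint. They also cover $a^{-1}(O')\cap b^{-1}(\Gamma')$, because $M$ is proper over $Z\times Z$. The union of the isomorphisms attached to the $O_i$ is the required bijection.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHH23} J.~Alper, D.~Halpern-Leistner, and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023).

\bibitem{BG02} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002).

\bibitem{BK22} A.~Braverman and D.~Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proceedings of the ICM 2022, arXiv:2112.08139.

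\bibitem{BKP24} A.~Braverman, D.~Kazhdan, and A.~Polishchuk, \emph{Schwartz $\kappa$-densities for the moduli stack of rank $2$ bundles on a curve over a local field}, arXiv:2401.01037.

\bibitem{BrK05} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progress in Mathematics 231, Birkh\"auser, 2005.

\bibitem{Co26} \emph{Compactness of Hecke operators for $\op{PGL}_2$-bundles over local fields}, arXiv:2612.36478.

\bibitem{DS99} C.~De~Concini and T.~A.~Springer, \emph{Compactification of symmetric varieties}, Transform. Groups \textbf{4} (1999).

\bibitem{EFK23} P.~Etingof, E.~Frenkel, and D.~Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023).

\bibitem{Ga09} S.~Garibaldi, \emph{Vanishing of trace forms in low characteristics}, with an appendix by A.~Premet, Algebra Number Theory \textbf{3} (2009).

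\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} II and IV$_3$, Publ. Math. IH\'ES \textbf{8} (1961) and \textbf{28} (1966).

\bibitem{KP26} D.~Kazhdan and A.~Polishchuk, \emph{$L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.

\bibitem{Sc16} S.~Schieder, \emph{Geometric Bernstein asymptotics and the Drinfeld--Lafforgue--Vinberg degeneration for arbitrary reductive groups}, preprint, 2016.

\end{thebibliography}

\end{document}
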